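\documentclass[10pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\Af}{\mathbb A_{\mathrm{fin}}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Zeros of $L$-functions of noncongruence cusp forms]{Zeros of $L$-functions of noncongruence cusp forms off the critical line}
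\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a cusp form of integral weight for a finite index subgroup of $\SL(\Z)$, and suppose that $f$ is not modular for any congruence subgroup. We prove that a positive proportion of the zeros $\beta+i\gamma$ of its $L$-function lie to the right of the critical line, and that the sum of $\beta-\frac12$ over those with $T<\gamma\le 2T$ is asymptotic to $\frac{T}{4\pi}\log\log T$. In particular, only congruence forms can satisfy the Riemann Hypothesis. We deduce this from a theorem on Dirichlet series whose dilated coefficient sequences are orthogonal, which also applies to Hurwitz zeta functions with algebraic irrational parameter. For cusp forms the orthogonality comes from a uniform spectral gap for noncongruence Hecke correspondences.
\end{abstract}

\maketitle

\section{Introduction}

A functional equation is not enough to keep the zeros of a Dirichlet series on the critical line. Davenport and Heilbronn \cite{DH} showed this in 1936 for Hurwitz and Epstein zeta functions. They twisted the coefficients by a completely multiplicative function of modulus one, found a zero of the twisted series, and recovered zeros of the original series by almost periodicity.

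The question has a natural setting in the theory of modular forms. Let
\[
f(\tau)=\sum_{n\ge1}a(n)n^{(k-1)/2}e^{2\pi in\tau/h}
\]
be a non-zero holomorphic cusp form of integral weight $k\geq1$ for a finite index subgroup of $\SL(\Z)$, and put $L_f(s)=\sum a(n)n^{-s}$, where $s=\sigma+it$. This function is entire, its functional equation has critical line $\sigma=\frac12$, and it has $\sim\frac T\pi\log T$ zeros with $T<t\le 2T$. We call $f$ a \emph{congruence form} if it is modular for some congruence subgroup. Conrey and Ghosh \cite{CG} found zeros with $\sigma>1$ when $f$ is the square of the discriminant function, and Booker and Thorne settled the congruence case in general.

\begin{theorem}[{Booker--Thorne, \cite[Theorem 1.1]{BT}}]\label{thm:BT}
If $f\in S_k(\Gamma_1(N))$ and $L_f(s)\ne0$ for $\sigma>1$, then $f$ is an eigenfunction of $T_p$ for every prime $p\nmid N$.
\end{theorem}

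The zeros off the line are expected to be rare in these examples. Indeed, Bombieri and Hejhal \cite{BH} proved, under the Riemann Hypothesis and a spacing hypothesis for the summands, that almost all zeros of a real linear combination of Euler products with a common functional equation are on the line.

These results depend on writing $L_f$ in terms of Euler products. No such expression is available for noncongruence forms, on which the Hecke operators give no new information, by the work of Serre, Thompson \cite{Th} and Berger \cite{Be}. For Dirichlet series without Euler product there are general theorems of Balasubramanian and Ramachandra (see for instance \cite{BR}), but the $\gg T\log T$ zeros that they provide lie in strips $|\sigma-\frac12|\le\delta$. As far as we know, it has remained open whether the $L$-function of a noncongruence form can satisfy the Riemann Hypothesis, or the conclusion of the Bombieri--Hejhal theorem.

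In this paper we show that both answers are negative, for every noncongruence form. We use a random twist, and we replace the Euler product by orthogonality relations of the kind that appear in the Daboussi--K\'atai criterion \cite{Kat}. The analytic part of the argument needs only the following axioms.

Let $F(s)=\sum a(n)n^{-s}$ be a non-zero Dirichlet series and $S$ a finite set of primes. Write $n_S$ for the largest divisor of $n$ composed of primes in $S$. For $m=m_S$ put $b_m(n)=a(mn)$ if $n_S=1$, and $b_m(n)=0$ otherwise. We say that $F\in\mathcal D$ if the following hold for some $S$ and some weight $W(x)=x^{k-1}e^{-x}$, with $k\geq1$ an integer.
\begin{enumerate}[(D1),leftmargin=.45in]
\item $\sum_{n\le x}|a(n)|^2\ll x$, and
$\displaystyle\lim_{M\to\infty}\limsup_{x\to\infty}\frac1x\sum_{n\le x,\ n_S>M}|a(n)|^2=0$.
\item $F$ continues holomorphically to $\sigma>\frac12$, and for $\frac12<\sigma\le2$ and $T\ge1$
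\[
\int_{-T}^T|F(\sigma+it)|^2dt\ll \frac{T}{\sigma-1/2}.
\]
\item For each $b=b_m$ which is not identically zero there are $c,A,\delta>0$ such that, for all $x\geq1$ and all $u,v\geq1$ with $(uv)_S=1$,
\[
\sum_n b(un)\overline{b(vn)}\,W(n/x)=c\,x\,1_{u=v}+O_m\big((uv)^Ax^{1-\delta}\big).
\]
\end{enumerate}

Let $\chi$ be the completely multiplicative function whose values at the primes are independent and uniform on the unit circle. By (D1), $F(s,\chi)=\sum a(n)\chi(n)n^{-s}$ is a random holomorphic function on $\sigma>\frac12$, as in Bagchi \cite{Ba}. Let $t$ be uniform on $[T,2T]$. We magnify a neighbourhood of the critical line by a factor $L$, setting
\[
\Psi_L(w)=L^{-1/2}F\Big(\frac12+\frac wL,\chi\Big),\qquad
\Phi_{L,T}(w;F)=L^{-1/2}F\Big(\frac12+\frac wL+it\Big).
\]
Both are random elements of the space $\mathcal H$ of holomorphic functions on $\re w>0$, with the topology of locally uniform convergence.

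\begin{definition}
A sequence of pairs $(L,T)$ is \emph{admissible} if $L\to\infty$ and $(\log T)/L\to\infty$. A function $G$ holomorphic for $\sigma>\frac12$ is \emph{negligible} if $\Phi_{L,T}(\cdot\,;G)\to0$ in probability in $\mathcal H$ along every admissible sequence.
\end{definition}

\begin{proposition}\label{prop:main}
Let $F\in\mathcal D$.
\begin{enumerate}[a),leftmargin=.35in]
\item For large $L$ we have $\E\log|F(\frac12+\frac1L,\chi)|=\frac12\log L+O(1)$.
\item If $\Psi_L$ converges in law along an admissible sequence, then $\Phi_{L,T}(\cdot\,;F)$ converges to the same law.
\end{enumerate}
\end{proposition}

The second derivative of the mean of $\log|F|$ measures the frequency of zeros, as in the theory of Jessen and Tornehave \cite{JT}. This leads to the following theorem. Zeros are always counted with multiplicity.

\begin{theorem}\label{thm:general}
Let $F\in\mathcal D$, let $G$ be negligible, and let $\beta+i\gamma$ run over the zeros of $F+G$. There is $\eta>0$ such that, for $T\geq T_0$ and uniformly for $\frac12<\sigma\le\frac12+\eta$,
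\begin{equation}\label{eq:count}
\#\{\beta>\sigma,\ T<\gamma\le2T\}\gg T\min\Big(\log T,\frac1{\sigma-1/2}\Big).
\end{equation}
Moreover
\begin{equation}\label{eq:sum}
\sum_{\beta>1/2,\ T<\gamma\le 2T}\Big(\beta-\frac12\Big)\ge\Big(\frac1{4\pi}+o(1)\Big)T\log\log T.
\end{equation}
\end{theorem}

\subsection{Applications}

Our main result is the first of the following two applications.

\medskip
\noindent\textbf{Noncongruence cusp forms.}

\begin{theorem}\label{thm:modular}
Let $f$ be a cusp form of integral weight for a finite index subgroup of $\SL(\Z)$ which is not a congruence form. Then the zeros of $L_f$ satisfy \eqref{eq:count}. In particular, a positive proportion of them have $\beta>\frac12$. Furthermore
\[
\sum_{\beta>1/2,\ T<\gamma\le 2T}\Big(\beta-\frac12\Big)\sim\frac{T}{4\pi}\log\log T.
\]
\end{theorem}

A congruence form of period $1$ is modular for some $\Gamma_1(N)$. So Theorems \ref{thm:BT} and \ref{thm:modular} give the following statement.

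\begin{corollary}
Let $f\neq0$ be a cusp form of integral weight $k$ for any finite index subgroup of $\SL(\Z)$. If almost all zeros of $L_f$ are on the critical line, then $f$ is a congruence form. If $L_f(s)\ne0$ for $\sigma>\frac12$, then for some $N$ the form $f(h\tau)$ lies in $S_k(\Gamma_1(N))$ and is an eigenfunction of all $T_p$ with $p\nmid N$.
\end{corollary}

This may be compared with the theorem of Calegari, Dimitrov and Tang \cite{CDT}, where the congruence property is deduced from the integrality of the coefficients.

The difficulty in verifying (D3) is that $\delta$ must be independent of $u$ and $v$, while Selberg's eigenvalue bound does not apply to noncongruence groups. We overcome it with the next theorem, a quantitative counterpart of the results in \cite{Th,Be}. Put $t_n=\mat n001$.

\begin{theorem}\label{thm:gap}
Let $\rho$ be a finite-dimensional unitary representation of $\SL(\Z)$ with finite image, in which no congruence subgroup fixes a non-zero vector. There are $c>0$ and $n_0$ such that, for all $n>n_0$, the Laplacian on $\Gamma_0(n)\backslash\HH$ twisted by $\gamma\mapsto\rho(\gamma)\otimes\overline{\rho(t_n\gamma t_n^{-1})}$ has its spectrum in $[c,\infty)$.
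\end{theorem}

\noindent\textbf{Hurwitz zeta functions.} Heap and Sahay \cite{HS} found the order of the fourth moment of $\zeta(\frac12+it,\alpha)$ for irrational $\alpha$ of irrationality exponent less than $3$, and they conjectured Gaussian behaviour for almost all $\alpha$. For the zeros we obtain the following.

\begin{corollary}\label{cor:hurwitz}
Let $0<\alpha<1$ be irrational and not a Liouville number, for instance algebraic. Then $\zeta(s,\alpha)$ has $\gg T\log T$ zeros with $\sigma<\frac12$ and $T<t\le2T$.
\end{corollary}

\begin{remark}
We use compactness, so the constants are not effective. We make no claim about zeros with $\sigma>1$. Nor do we treat non-arithmetic Fuchsian groups, for which we do not prove (D3).
\end{remark}

\section{Distribution of short Dirichlet polynomials}

Put $\chi_t(n)=n^{-it}$. A Dirichlet polynomial of length $T^{o(1)}$ has asymptotically the same moments at $\chi_t$ as at $\chi$. In our situation the moments may grow too fast to determine a law, and the aim of this section is to compare the laws nevertheless.

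\begin{proposition}\label{prop:transfer}
Let $T=T_j\to\infty$. For each $j$ split the primes into two sets, and write accordingly $(\chi(p))_p=(\chi',z)$. Let $P_j(\chi)=\sum_{n\le T^{o(1)}}c_j(n)\chi(n)$, with coefficients in a fixed space $\C^r$. Suppose that the degree of $P_j$ in $z$ and $\sup_{\chi'}\E_z|P_j|^2$ are bounded. Then $\E\phi(P_j(\chi_t))-\E\phi(P_j(\chi))\to0$ for every bounded Lipschitz function $\phi$.
\end{proposition}

We follow the strategy of Kane \cite{Kan}, who expresses a Gaussian polynomial in terms of polynomials with small moments. Here the decomposition must also depend polynomially on $\chi'$.

A \emph{tensor} of order $d$ is a finitely supported array $A$ indexed by $d$-tuples of coordinates of $z$. We write $|A|$ for its Euclidean norm and $A[z]=\sum A_{p_1\dots p_d}z_{p_1}\cdots z_{p_d}$. For $1\le a<d$, let $M_a(A)$ be $A$ viewed as a matrix whose rows are indexed by the first $a$ indices. Let $\vartheta(A)$ be the largest operator norm of these matrices, with $\vartheta(A)=0$ if $d=1$. The next lemma is a crude analogue of the bounds of Lata\l a \cite{La}.

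\begin{lemma}\label{lem:moments}
For every integer $q\geq1$ we have $\E|A[z]|^{2q}\le(qd)!\,|A|^{2q}$. If $A$ is symmetric, then
\[
\E|A[z]|^{2q}\le q!\,(d!)^q|A|^{2q}+(qd)!\,\vartheta(A)|A|^{2q-1}.
\]
\end{lemma}

\begin{proof}
For $B$ of order $n$, orthogonality of monomials gives
$\E|B[z]|^2\le n!\,|\mathrm{Sym}\,B|^2=\sum_{\pi}\langle\pi B,B\rangle$, where $\pi$ permutes the $n$ indices. Taking $B=A^{\otimes q}$ gives the first bound.

If $A$ is symmetric, each of the $q!(d!)^q$ permutations that preserve the partition into $q$ blocks contributes $|A|^{2q}$. For any other $\pi$, some copy of $A$ and some copy of $\overline A$ share exactly $a$ indices, with $1\le a<d$. Summing over these indices produces a tensor of norm $|M_a^*M_a|\le\vartheta(A)|A|$. We bound the remaining summations by Cauchy--Schwarz, two tensors at a time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
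It suffices to prove convergence along each non-principal ultrafilter, and all limits in $j$ are taken along a fixed one. We enlarge the probability spaces of $\chi$ and of $t$ by the same infinite sequence of independent standard complex Gaussians.

Call $g=(g_j)$ \emph{short} if
\[
g_j=\sum_{m,n\le H_j}c_j(m,n)\chi(m)\overline{\chi(n)},\qquad \lim\frac{\log H_j}{\log T_j}=0,
\]
where for each $j$ the coefficients depend on finitely many of the Gaussians, and if $\|g\|_q=\lim(\E|g_j|^q)^{1/q}$ is finite for all $q$. A \emph{short tensor} is a sequence of tensors of fixed order, indexed by primes up to $H_j$, whose entries have this form and do not involve $z$, and for which all $\||A|\|_q$ are finite. By Lemma \ref{lem:moments}, $A\mapsto A[z]$ maps short tensors continuously to short sequences.

Both spaces are complete for these seminorms. Indeed, suppose that $\|g^{(i)}-g^{(i+1)}\|_i<2^{-i}$. Let $J_i$ be the set of $j\ge i$ such that, for all $i'\le i$, the $j$-th terms satisfy the $i'$-th inequality and $H_j^{(i')}<T_j^{1/i'}$. These sets decrease and belong to the ultrafilter. Setting $g_j=g_j^{(i)}$ on $J_i\setminus J_{i+1}$ defines a limit.

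Short sequences form an algebra closed under conjugation. Termwise integration gives $\E g_j(\chi_t)-\E g_j(\chi)\ll H_j^2T_j^{-1}(\E|g_j|^2)^{1/2}$. Hence all mixed moments of short sequences have the same limits in the two models.

Call $g$ \emph{subexponential} if $\|g\|_q\ll q$. The joint limit law of finitely many subexponential short sequences is determined by its moments, so it is the same in the two models. The same then holds in the algebra generated by such sequences, and in its closure $\mathcal T$, which is again an algebra. Each coordinate of $P_j$ is a sum of boundedly many terms $A[z]$ with $|A|=O(1)$. So it is enough to prove the following claim.

\smallskip
\emph{If $A$ is a short tensor and $|A|^2$ is subexponential, then $A[z]\in\mathcal T$.}
\smallskip

We use induction on the order $d$, the case $d=0$ being clear. Call a short tensor $B$ \emph{normalized} if the limit law of $|B|$ is supported in $[0,1]$. The limit law $\mu$ of $|A|^2$ has exponential tails, so polynomials are dense in $L^q(\mu)$ for all $q<\infty$. By completeness, $(1+\epsilon|A|^2)^{-1/2}A$ therefore agrees with a short tensor in all the seminorms. It tends to $A$ as $\epsilon\to0$. After scaling and symmetrizing, we may thus assume that $A$ is normalized and symmetric.

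Let $\mathcal C$ be the set of normalized symmetric short tensors $B$ of order $d$ such that $(A-B)[z]\in\mathcal T$. It is convex and closed, and it contains $A$. A minimizing sequence for $\||B|\|_2$ is Cauchy for $q=2$ by the parallelogram law, and hence for all $q$ by interpolation. So the minimum is attained, say at $B$.

Fix $1\le a<d$, and put $M=M_a(B)$ and $B'=\mathrm{Sym}(MM^*M)$. Let $\xi,\zeta$ be independent standard Gaussian vectors, made of Gaussians not used so far. Then
\[
B'[z]=\E_{\xi,\zeta}\Big((M\xi)[z]\cdot(\xi^*M^*\zeta)\cdot(\zeta^*M)[z]\Big).
\]
Since $B$ is normalized, $|M\xi|^2$, $\xi^*M^*\zeta$ and $|\zeta^*M|^2$ are subexponential. By induction all three factors belong to $\mathcal T$. The average of $n$ copies of the product, formed with independent pairs $(\xi,\zeta)$, is within $O(n^{-1/2})$ of $B'[z]$ in $\|\cdot\|_2$, and it is bounded in every $\|\cdot\|_q$. By interpolation, $B'[z]\in\mathcal T$.

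Put $\theta=\operatorname{tr}(MM^*MM^*)$. Then $\langle B',B\rangle=\theta$ and $|B'|^2\le\theta|B|^2$, so
\[
|B-B'|^2\le|B|^2-\theta\,(2-|B|^2).
\]
It follows that $B-B'\in\mathcal C$, and minimality forces $\lim\E\theta=0$. As this holds for each $a$, we get $\vartheta(B)\to0$ in probability. Lemma \ref{lem:moments} now gives $\|B[z]\|_{2q}^{2q}\le q!(d!)^q$. So $B[z]$ is subexponential, and $A[z]=(A-B)[z]+B[z]$ lies in $\mathcal T$.
\end{proof}

\section{Proof of Proposition \ref{prop:main}}

We call an integer \emph{$Y$-smooth} if all its prime factors are at most $Y$, and \emph{$Y$-rough} if they all exceed $Y$. We always take $Y$ larger than the primes in $S$, and we put $\chi'=(\chi(p))_{p\le Y}$ and $z=(\chi(p))_{p>Y}$. From (D1) we have
\begin{equation}\label{eq:tail}
\sum_{n\ge X}|a(n)|^2n^{-1-2\eta}\ll \eta^{-1}X^{-2\eta}\qquad(X\ge1,\ 0<\eta\le1),
\end{equation}
and likewise for each $b_m$.

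Conditioning on $\chi'$ is familiar from Harper's work \cite{Ha} on random multiplicative functions, where the conditional variance fluctuates wildly. The next lemma shows that under (D3) it hardly depends on $\chi'$.

\begin{lemma}\label{lem:sieve}
Let $b=b_m\neq0$. There is $B\geq 1$ such that, if $Y$ is large, $K\ge Y$ and $R\ge K^B$, then
\[
\sum_{r\ Y\text{-rough}}\Big|\sum_h\alpha_h\,b(hr)\Big|^2W(r/R)\asymp\frac R{\log Y}\sum_h|\alpha_h|^2
\]
for all complex $\alpha_h$ supported on $h\le K$ with $h_S=1$.
\end{lemma}

\begin{proof}
The summand is non-negative and vanishes unless $r_S=1$. Let $d\le R$ with $d_S=1$. By (D3), its sum over all multiples $r$ of $d$ is
\[
\Big(\frac{cR}d+O\big(K(Kd)^{2A}R^{1-\delta}\big)\Big)\sum_h|\alpha_h|^2 .
\]
Apply the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} in dimension one, with level $Y^{s_0}$ for a large constant $s_0$. Both main terms are $\asymp R(\log Y)^{-1}\sum|\alpha_h|^2$. The total remainder is $\ll K^{O(1)}R^{1-\delta}\sum|\alpha_h|^2$, which is of smaller order if $B$ is large.
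\end{proof}

\begin{lemma}\label{lem:mahler}
If $P(z)$ is homogeneous of degree $d$ with square-summable coefficients, then
\[
\E\log|P|\ge\tfrac12\log\E|P|^2-O(d^2),
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
Since $\E\log|P|$ is upper semicontinuous in $L^2$, we may assume that there are finitely many variables, and also that $d\geq1$. By subharmonicity, the mean of $\log|P|$ over the torus is at least its mean for the normalized Lebesgue measure $\mu$ on the polydisc. Orthogonality of monomials gives $\|P\|_{L^2(\mu)}^2\ge2^{-d}\E|P|^2$. The Carbery--Wright inequality \cite{CW}, valid on every convex body with an absolute constant, states that $\mu(|P|\le\epsilon\|P\|_{L^2(\mu)})\ll d\epsilon^{1/d}$. Integrating this bound gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} a)]
The upper bound follows from \eqref{eq:tail} and the concavity of the logarithm.

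For the lower bound we use two facts about a function in the Hardy space $H^2$ of the disc. The mean of its log-modulus on the unit circle is at least the log-modulus of its first non-zero coefficient, and it is at least the corresponding mean on any smaller circle. We apply the first fact to the variables $\chi(p)$, $p\in S$, in turn. This allows us to replace $a$ by some $b=b_m\ne0$, at a cost of $O(1)$. Now take $Y=e^L$ and $B$ as in Lemma \ref{lem:sieve}. By the second fact, applied to each $p\le Y$, it suffices to bound $\E\log|G|$ from below, where
\[
G=\sum_{r\ Y\text{-rough}}\frac{\chi(r)}{r^{1/2+1/L}}\sum_{h\ Y\text{-smooth}}\frac{b(hr)\chi(h)}{h^{1/2+(2B+2)/L}}.
\]

We first show that $V=\E_z|G|^2$ is rarely small. Let $\ell\ge1$ and $K=Y^\ell$. Write $G=G'+G''$, where $G'$ contains the terms with $h\le K$. Let $R$ run over the numbers $2^iK^B\le K^{2B}$ with $i\geq0$. There are at least $L$ of them, and
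\[
\sum_RR^{-1}W(r/R)\ll e^{4B\ell}\,r^{-1-2/L}.
\]
Moreover $\sum_{h\le Y,\,h_S=1}h^{-1-(4B+4)/L}\gg L$. So Lemma \ref{lem:sieve} gives $\E_z|G'|^2\gg e^{-4B\ell}L$ for every $\chi'$. On the other hand, \eqref{eq:tail} gives $\E|G''|^2\ll e^{-(4B+2)\ell}L$. By the triangle inequality and Markov's inequality, there is $c_1>0$ such that
\begin{equation}\label{eq:V}
\mathbb P\big(V<c_1e^{-4B\ell}L\big)\ll e^{-2\ell}\qquad(\ell\ge1).
\end{equation}

Let $G_d$ be the part of $G$ of degree $d$ in $z$, and put $V_d=\E_z|G_d|^2$. By \eqref{eq:tail}, $\E V_d\ll Le^{-2d}$. Hence $V^*=\sum e^dV_d$ and $M=\sum|G_d|$ satisfy $\E V^*\ll L$ and $\E M\ll L^{1/2}$. Let $d=d(\chi')$ be the least index with $V_d\ge2^{-d-1}V$. Then $(e/2)^d\le2V^*/V$, so \eqref{eq:V} gives $\E d^2\ll1$. By Lemma \ref{lem:mahler} and \eqref{eq:V},
\[
\E\log|G_d|\ge\tfrac12\E\log V-O(1)\ge\tfrac12\log L-O(1).
\]

Finally, $g(\zeta)=\sum_iG_i\zeta^i$ is bounded by $M$ on the unit disc. Let $I$ be the mean of $\log|g|$ on the unit circle. On $|\zeta|=\frac12$ the Poisson kernel is at least $\frac13$, so there $\log|g|\le\frac13I+\frac23\log M$. Cauchy's estimate gives
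\[
I\ge3\log|G_d|-3d\log2-2\log M.
\]
The rotations $z\mapsto\zeta z$ preserve the measure, so $\E I=\E\log|G|$. Therefore $\E\log|G|\ge\frac32\log L-\log L-O(1)$, as required.
\end{proof}

For part b), fix a smooth $\psi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $F_D(s)=\sum a(n)n^{-s}\psi\big(\frac{\log n}{DL}\big)$.

\begin{lemma}\label{lem:approx}
Let $F$ be a Dirichlet series satisfying \textup{(D2)}. Fix $w$ with $x=\re w>0$, and let $D\ge2/x$. Along an admissible sequence,
\[
\limsup\E|\Phi_{L,T}(w;F-F_D)|^2\ll x^{-1}e^{-Dx}.
\]
\end{lemma}

\begin{proof}
Let $\widehat\psi(\xi)=-\xi^{-1}\int\psi'(u)e^{u\xi}du$. It has residue $1$ at $0$, decays rapidly in vertical strips, and is $\ll e^{\re\xi}|\xi|^{-3}$ for $\re\xi\le-1$. By (D2), $F$ has polynomial growth in closed half-planes inside $\sigma>\frac12$. For $\sigma=\frac12+\frac xL$, Laplace inversion and a shift of contour give
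\[
F_D(s)-F(s)=\frac1{2\pi i}\int_{\re\xi=-Dx/2}F\Big(s+\frac\xi{DL}\Big)\widehat\psi(\xi)\,d\xi .
\]
The lemma follows from Minkowski's inequality and (D2) on the line $\frac12+\frac x{2L}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} b)]
By \eqref{eq:tail} and (D2), the second moments of $\Psi_L(w)$ and $\Phi_{L,T}(w;F)$ are locally bounded. So both families are tight in $\mathcal H$, and it is enough to compare their joint laws at finitely many points $w$.

Let $D,M,H$ be large and $\epsilon$ small, and put $Y=e^{\epsilon L}$ and $K=Y^H$. Write $n=mhr$, where $m=n_S$, $h$ is $Y$-smooth and $r$ is $Y$-rough. Take $B$ large in terms of $M$, so that in particular Lemma \ref{lem:sieve} holds for all $m\le M$. Define
\[
\mathcal G=\{n: m\le M,\ h\le K,\ K^B<r\le e^{DL/2}\},\qquad
P(w,\chi)=L^{-1/2}\sum_{n\in\mathcal G}\frac{a(n)\chi(n)}{n^{1/2+w/L}}.
\]
This polynomial has length $T^{o(1)}$ and degree at most $D/\epsilon$ in $z$. We have $\sum_{h\ Y\text{-smooth}}1/h\ll\log Y$, and $r$ lies in $O(DL)$ dyadic ranges. So Lemma \ref{lem:sieve} gives $\E_z|P|^2\ll_MD$ for every $\chi'$, and Proposition \ref{prop:transfer} applies to $P$.

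It remains to show that $P$ approximates $\Psi_L$ and $\Phi_{L,T}$ arbitrarily well in mean square. Put $x=\re w$. For small $\epsilon$ we have $\mathcal G\subset[1,e^{DL}]$. By Lemma \ref{lem:approx} and the mean value theorem for $F_D$, it suffices to take $D$ large and to make
\[
\limsup\frac1L\sum_{n\notin\mathcal G}|a(n)|^2n^{-1-2x/L}
\]
small. The terms with $n>e^{DL/2}$ contribute $O_x(e^{-Dx})$. Those with $m>M$ contribute an amount tending to $0$ as $M\to\infty$, by (D1). Those with $n\le MK^{B+1}$ contribute $O(\epsilon HB)$.

The remaining terms have $m\le M$, $h>K$ and $hr>Y^B$. For $X\ge Y^B$ and $d\le Y^2$, (D3) gives
\[
\sum_{d\mid n}|b_m(n)|^2W(n/X)\ll_M X/d.
\]
If a prime power larger than $Y$ divides $h$, then so does some $p^i\in(Y,Y^2]$ with $i\ge2$. Such integers have total weight $\ll_M X\sum_{p}\min(Y^{-1},p^{-2})\ll XY^{-1/2}$. For the others $\log h=\sum_{d\mid hr,\,d\le Y}\Lambda(d)$, so those with $h>K$ have weight $\ll_MX(\log Y)/\log K=X/H$. Summing over dyadic $X$, we find that the remaining terms contribute $O_{M,x}(1/H)$. We conclude by choosing $D$ and $M$ first, then $H$, and then $\epsilon$.
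\end{proof}

\section{Proof of Theorem \ref{thm:general}}

Take an admissible sequence. By tightness we may pass to a subsequence along which $\Psi_L$ converges in law, say to $\Psi$. By Proposition \ref{prop:main} b), $\Phi_{L,T}(\cdot\,;F+G)$ converges to the same law. This remains true if $t$ is restricted to $[T,2T-1]$.

The law of $\Psi$ is invariant under vertical translations, because $\chi\chi_t$ has the same law as $\chi$ for each fixed $t$. We also have $\E|\Psi(x)|^2\ll1/x$ for $x>0$. Apply Proposition \ref{prop:main} a) with $L/x$ in place of $L$. Since $\log^+|\Psi_L(x)|$ is uniformly integrable, the lower bound passes to the limit. Thus
\[
\E\log|\Psi(x+iy)|=-\tfrac12\log x+O(1)\qquad(x>0),
\]
where the constant depends only on $F$. In particular $\Psi\not\equiv0$ almost surely.

Let $Q\ge2$. Choose a smooth $\theta:\R\to[0,1]$, supported in $(0,Q)$ and equal to $1$ on $[1,Q-1]$, with $\theta'$ and $\theta''$ bounded independently of $Q$. Choose a smooth $\omega\ge0$ of integral $1$ supported in $(0,1)$. Put $\phi(x+iy)=x\,\theta(\log x)\,\omega(y)$. Since $(x\theta(\log x))''=x^{-1}(\theta'+\theta'')(\log x)$, Green's formula gives
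\[
\E\sum_{\Psi(w)=0}\phi(w)=\frac1{2\pi}\int\Big(-\frac u2+O(1)\Big)\big(\theta'(u)+\theta''(u)\big)\,du=\frac Q{4\pi}+O(1).
\]

The sum of $\phi$ over the zeros is a non-negative functional, continuous at every non-zero element of $\mathcal H$. So the lower limit of its expectation for $\Phi_{L,T}(\cdot\,;F+G)$ is at least $Q/4\pi-O(1)$. A zero $\beta+i\gamma$ of $F+G$ corresponds to $w=L(\beta-\frac12)+iL(\gamma-t)$, and the integral of $\phi(w)$ over $t$ is at most $\beta-\frac12$. The admissible sequence was arbitrary. Hence there are a constant $C$ independent of $Q$, and a number $A_Q$, such that
\begin{equation}\label{eq:block}
\sum_{\substack{1/L<\beta-1/2<e^Q/L\\ T<\gamma\le2T}}\Big(\beta-\frac12\Big)\ge\Big(\frac Q{4\pi}-C\Big)T
\qquad\text{for }A_Q\le L\le\frac{\log T}{A_Q}.
\end{equation}

Fix $Q\ge4\pi(C+1)$. The sum then has at least $e^{-Q}TL$ terms, and \eqref{eq:count} follows on taking $L=\min\big((\sigma-\frac12)^{-1},A_Q^{-1}\log T\big)$.

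For \eqref{eq:sum}, add up \eqref{eq:block} for $L=A_Qe^{iQ}$ with $0\le i\le Q^{-1}\log\log T-O_Q(1)$. The ranges of $\beta$ are disjoint, so we get the lower bound $(\frac1{4\pi}-\frac CQ+o(1))T\log\log T$. Letting $Q\to\infty$ completes the proof. \qed

\begin{proof}[Proof of Corollary \ref{cor:hurwitz}]
Let $F_\alpha(s)=\sum e^{2\pi in\alpha}n^{-s}$, and take $S=\emptyset$ and $k=1$. Condition (D1) is clear. For $|t|\le T$ and $C=C(\alpha)$ large, the Kusmin--Landau inequality shows that the terms with $n>CT$ contribute $O(T^{-\sigma})$. So (D2) follows from the mean value theorem. For $u\ne v$ the geometric series in (D3) is $\ll\|(u-v)\alpha\|^{-1}\ll(uv)^A$, where $\|\cdot\|$ is the distance to $\Z$. Thus $F_\alpha\in\mathcal D$. In Hurwitz's formula
\[
\zeta(1-s,\alpha)=\Gamma(s)(2\pi)^{-s}e^{-\pi is/2}\big(F_\alpha(s)+e^{\pi is}F_{-\alpha}(s)\big)
\]
the last summand decays exponentially as $t\to+\infty$, so it is negligible. We apply Theorem \ref{thm:general} and take complex conjugates.
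\end{proof}

\section{Proof of Theorem \ref{thm:gap}}

We shall show that small eigenvalues give approximate isomorphisms between a constituent of $\rho$ and its rational conjugates, and that these can be made exact. We begin with the group theory that rules out exact isomorphisms.

Let $\widehat G$ be the completion of $\SL(\Q)$ for the topology defined by the finite index subgroups of $\SL(\Z)$. There is an exact sequence
\[
1\to C\to\widehat G\to\SL(\Af)\to1,
\]
where the congruence kernel $C$ is the intersection of the closures of the congruence subgroups. The group $\SL(\Af)$ acts with open stabilizers on the classes of continuous irreducible representations of the profinite group $C$. We use the following known results.
\begin{enumerate}[(i),leftmargin=.4in]
\item The profinite completion of $\SL(\Z[1/p])$ is $K^p=\prod_{\ell\ne p}\SL(\Z_\ell)$ (Mennicke, Serre; see \cite{Ser}).
\item A finite central extension of $\SL(\Q_p)$ with dense commutator subgroup has cyclic kernel, of order at most the number of roots of unity in $\Q_p$ (Moore \cite{Mo}).
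\item A topological central extension of $\SL(\Af)$ by the circle which splits over $\SL(\Q)$ is trivial (\cite{Mo}; see also \cite{PR}).
\item A proper open subgroup of $\SL(\Q_p)$ is compact (Tits; see \cite{Pr}).
\end{enumerate}
The next lemma follows ideas of Deligne \cite{De} and of Serre \cite{Th}.

\begin{lemma}\label{lem:kernel}
For every prime $p$, the only irreducible representation of $C$ whose class is fixed by $\SL(\Q_p)$ is the trivial one.
\end{lemma}

\begin{proof}
The set $\mathcal X$ of fixed classes is stable under $\SL(\Af)$, since $\SL(\Q_p)$ is normal. Any finite subset of $\mathcal X$ lies in a finite subset $\mathcal O$ that is stable under $U=\SL(\Q_p)\times K^p$. Divide the preimage of $U$ in $\widehat G$ by the common kernel of the members of $\mathcal O$. We get an extension $E$ of $U$ by a finite quotient $A$ of $C$, and $\SL(\Z[1/p])$ is dense in $E$.

Let $Z$ be the group of elements of $E$ that lie over $\SL(\Q_p)$ and centralize $A$. It maps onto $\SL(\Q_p)$, which has no proper subgroup of finite index. The closure $Z'$ of $[Z,Z]$ is normal in $E$, and it is an extension as in (ii). The group $E/Z'$ is a profinite extension of $K^p$ by $A/(A\cap Z')$, in which $\SL(\Z[1/p])$ is dense. By (i), $A\subset Z'$. Hence $A$ is cyclic of order bounded independently of $\mathcal O$.

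Thus $\mathcal X$ is a finite set of characters. Since $\SL(\Q)$ has no proper subgroup of finite index, each $\pi\in\mathcal X$ is fixed by $\SL(\Q)$, and therefore by $\widehat G$. Pushing out along $\pi$ and applying (iii), we see that $\pi$ extends to a continuous character of $\widehat G$. This character is trivial, because $\SL(\Q)$ is perfect and dense.
\end{proof}

In the rest of this section a \emph{representation} $\pi$ is a finite-dimensional unitary representation, with finite image, of some congruence subgroup. Let $\mathcal S(\pi)$ be the space of functions $U$ on $\HH$ such that $U(\gamma\tau)=\pi(\gamma)U(\tau)$ for all $\gamma$ in some congruence subgroup depending on $U$, and such that $|U|$ and $|\nabla U|$ are square integrable on the quotient. Norms $\|\cdot\|$ refer to the hyperbolic probability measure, and matrices carry the Hilbert--Schmidt norm. Put
\[
\lambda(\pi)=\inf_{0\neq U\in\mathcal S(\pi)}\|\nabla U\|^2/\|U\|^2 .
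\]
For $g\in\mathrm{GL}_2^+(\Q)$ let $\pi^g(\gamma)=\pi(g\gamma g^{-1})$. The map $U\mapsto U\circ g$ sends $\mathcal S(\pi)$ to $\mathcal S(\pi^g)$ and preserves both norms.

Selberg's bound $\lambda_1\geq3/16$ for congruence subgroups \cite{Sel} applies to the scalar function $|U|$. If $\mu$ is the mean of $|U|$, it gives
\begin{equation}\label{eq:selberg}
\big\||U|-\mu\big\|^2\le\tfrac{16}3\|\nabla U\|^2.
\end{equation}

\begin{lemma}\label{lem:low}
For each $r$ there is $c_r\in(0,\frac14)$ with the following property. If $\dim\pi=r$ and $\lambda=\lambda(\pi)<c_r$, then $\lambda$ is an eigenvalue of the Laplacian on $\mathcal S(\pi)$, its eigenspace $\mathcal E$ is finite-dimensional, and
\[
\operatorname{dist}(U,\mathcal E)^2\ll_\pi\|\nabla U\|^2-\lambda\|U\|^2\qquad(U\in\mathcal S(\pi)).
\]
\end{lemma}

\begin{proof}
At each level the spectrum below $\frac14$ is discrete. Suppose that $U_0,\dots,U_r$ are orthonormal eigenfunctions with eigenvalues less than $c$. By \eqref{eq:selberg}, each $|U_a+i^mU_b|^2$ is within $O(\sqrt c)$ of its mean in $L^1$. By polarization, the matrix $(\langle U_a(\tau),U_b(\tau)\rangle)_{a,b}$ is within $O_r(\sqrt c)$ of the identity in $L^1$. But this matrix is singular for every $\tau$, which is a contradiction if $c=c_r$ is small.

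So at every level there are at most $r$ eigenvalues below $c_r$, counted with multiplicity. The corresponding eigenspaces increase with the level, and hence they stabilize. The lemma follows.
\end{proof}

For sequences of representations of one fixed dimension, write $\pi_j\approx\pi_j'$ if there are uniformly bounded $V_j\in\mathcal S(\Hom(\pi'_j,\pi_j))$ with
\[
\|\nabla V_j\|\to0,\qquad\|V_j^*V_j-I\|\to0 .
\]
Taking adjoints and products shows that this is an equivalence relation. It is compatible with forming $\Hom$, and with conjugating both sides by any sequence $g_j$. Put $u(x)=\mat1x01$.

\begin{lemma}\label{lem:rigid}
Let $h_j=u(x_j)$, where the $x_j$ are rational with denominators tending to infinity. If $\varpi\approx\varpi^{h_j}$ and $\lambda(\varpi)<c_{\dim\varpi}$, then some congruence subgroup fixes a non-zero vector of $\varpi$.
\end{lemma}

\begin{proof}
Let $\lambda$ and $\mathcal E$ be as in Lemma \ref{lem:low}. Let $\Theta$ be the matrix whose columns form an orthonormal basis of $\mathcal E$, and put $K=|\Theta|$. Given $\epsilon>0$, radial truncation gives a bounded equivariant $\Theta'$ with $\|\Theta-\Theta'\|+\|\nabla(\Theta-\Theta')\|<\epsilon$.

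The columns of $\Theta_j=V_j\cdot(\Theta'\circ h_j)$ belong to $\mathcal S(\varpi)$. For large $j$ their Gram matrix is $I+O(\epsilon)$, and each has squared gradient norm $\lambda+O(\epsilon)$. Here we use that $\Theta'$ is bounded, and that the distribution of $|\nabla\Theta'|\circ h_j$ does not depend on $j$. By Lemma \ref{lem:low}, $\|\Theta_j-\Theta O_j\|\ll\sqrt\epsilon$ for some constant unitary matrix $O_j$. Taking pointwise norms and letting $\epsilon\to0$, we obtain $\|K\circ h_j-K\|\to0$.

Now $K$ is a scalar $L^2$ function on a congruence quotient, and the Hecke correspondences defined by the $h_j$ have degree tending to infinity. By the theorem of Clozel, Oh and Ullmo \cite{COU}, $\langle K\circ h_j,K\rangle$ tends to the square of the mean of $K$. Hence $K$ is a non-zero constant.

Suppose that $\lambda=\nu(1-\nu)$ with $0<\nu<\frac12$. The Fourier expansion of a square integrable eigenfunction gives $\Theta(x+iy)=\Theta_0y^\nu+o(1)$ as $y\to\infty$. Then $K$ tends to $0$ or to $\infty$, which is impossible. So $\lambda=0$, and the columns of $\Theta$ are constant vectors.
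\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Choose $N\ge3$ so that $\rho(\Gamma(N))$ is as small as possible. Every congruence subgroup of $\Gamma(N)$ has the same image, and so does $C$. Thus the irreducible constituents of $\rho|_{\Gamma(N)}$ remain irreducible and non-trivial on all these groups.

Suppose that the theorem fails. Then there are constituents $\pi,\pi'$, integers $n_j\to\infty$, and $U_j\in\mathcal S(\Hom(\pi'^{\,t_{n_j}},\pi))$ with $\|U_j\|=1$ and $\|\nabla U_j\|\to0$. By \eqref{eq:selberg}, $|U_j|\to1$ in $L^2$. Replace $U_j$ by $U_j/\max(1,|U_j|)$, which does not increase the gradient. Then $U_jU_j^*\in\mathcal S(\Hom(\pi,\pi))$ has gradient tending to $0$. By Lemma \ref{lem:low} and Schur's lemma, $U_jU_j^*\to I/\dim\pi$ in $L^2$. In the same way, after composing with $t_{n_j}^{-1}$, we get $U_j^*U_j\to I/\dim\pi'$. These two matrices have the same non-zero eigenvalues, so the dimensions agree and $\pi\approx\pi'^{\,t_{n_j}}$.

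Let $h_j=u(N/n_j)$. Then $t_{n_j}h_j=u(N)t_{n_j}$ and $u(N)\in\Gamma(N)$, so
\[
\pi^{h_j}\approx\pi'^{\,t_{n_j}h_j}\cong\pi'^{\,t_{n_j}}\approx\pi .
\]
Fix a large $i$, and put $\varpi=\Hom(\pi^{h_i},\pi)$. By the last display, $\lambda(\varpi)<c_{\dim\varpi}$. Since $h_i$ and $h_j$ commute, we also have
\[
\varpi^{h_j}=\Hom\big((\pi^{h_j})^{h_i},\pi^{h_j}\big)\approx\varpi\qquad(j\to\infty).
\]
By Lemma \ref{lem:rigid}, $\pi^{h_i}$ and $\pi$ are isomorphic on a congruence subgroup, and hence on $C$.

The stabilizer $H$ of $\pi|_C$ in $\SL(\Af)$ therefore contains $h_i$ for all large $i$. Being closed, it contains the subgroup $u(Nn_i^{-1}\Z_p)$ of $\SL(\Q_p)$ for every $p$. By Lemma \ref{lem:kernel} and (iv), $H\cap\SL(\Q_p)$ is compact. For $p\nmid N$ it contains $\SL(\Z_p)$ and so equals it, whence $p\nmid n_i$. For $p\mid N$, compactness bounds the power of $p$ dividing $n_i$. So the $n_i$ are bounded, a contradiction.
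\end{proof}

\section{Proof of Theorem \ref{thm:modular}}

Replacing $f(\tau)$ by $f(h\tau)$, we may assume that $f$ has period $1$. We use the normalization $(f|g)(\tau)=(\det g)^{k/2}(c\tau+d)^{-k}f(g\tau)$.

Let $\Gamma$ be a normal subgroup of finite index in $\SL(\Z)$ that fixes $f$, and let $\Gamma^c$ be the smallest congruence subgroup containing $\Gamma$. Averaging over $\Gamma\backslash\Gamma^c$ commutes with the action of $\SL(\Z)$. So $f=f_0+f_1$, where $f_0$ is a congruence form, $f_1\ne0$ has average zero, and both have period $1$. The span $\mathcal V$ of the forms $f_1|\gamma$, $\gamma\in\SL(\Z)$, contains no non-zero congruence form, since such a form would be fixed by $\Gamma^c$. We shall prove that $L_{f_1}\in\mathcal D$ and that $L_{f_0}$ is negligible.

We first recall the classical mean square estimate. Any cusp form $f$ satisfies $y^{k/2}|f(\tau)|\ll\exp(-cy-cy/|\tau|^2)$ for some $c>0$, where $\tau=x+iy$. With $s'=s+\frac{k-1}2$ and $0<\theta<\pi$ we have
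\[
\int_0^\infty f(re^{i\theta})r^{s'-1}dr=(2\pi)^{-s'}\Gamma(s')e^{i(\pi/2-\theta)s'}L_f(s).
\]
Take $\theta=1/T$ and $\theta=\pi-1/T$. For $\frac12\le\sigma\le2$, Plancherel's theorem and Stirling's formula give
\begin{equation}\label{eq:meansquare}
\begin{aligned}
\int_{T\le|t|\le2T}|L_f(\sigma+it)|^2dt&\ll T^{2-2\sigma}\int_0^\infty e^{-c'(r+1/r)/T}r^{2\sigma-2}dr\\
&\ll T\min\Big(\frac1{\sigma-1/2},\log 2T\Big).
\end{aligned}
\end{equation}
This proves (D2) for every cusp form. The bound $\sum_{n\le x}|a(n)|^2\ll x$ follows from Parseval's identity.

Next we need equidistribution of closed horocycles, with polynomial dependence on the group. We use the wave equation, as in Lax and Phillips \cite{LP}.

\begin{lemma}\label{lem:horo}
Let $\phi$ be a smooth function on $\Gamma'\backslash\HH$, where $\Gamma'$ has index $I$ in $\SL(\Z)$. Suppose that all its derivatives decay rapidly at the cusps, that $|\phi|,|\nabla\phi|\le1$, and that its spectral support lies in $[\nu(1-\nu),\infty)$, with $0<\nu<\frac12$. Then the mean $\phi_0(y)$ of $\phi(x+iy)$ over $x\in\R$ is $\ll(Iy^{2\nu})^{1/3}$ for $0<y\le1$.
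\end{lemma}

\begin{proof}
Let $\Delta\geq0$ be the Laplacian, and put $\phi^{(r)}=\cos(r\sqrt{\Delta-1/4})\phi$ for $r\geq0$. Then $\|\phi^{(r)}\|\le e^{(1/2-\nu)r}$. Put $\omega(v)=e^{-v/2}\phi_0(e^v)$. The function $e^{-v/2}\phi^{(r)}_0(e^v)$ solves the one-dimensional wave equation, so it equals $\frac12(\omega(v+r)+\omega(v-r))$.

One period of the region $y>1$ embeds in $\Gamma'\backslash\HH$, and $|\omega|\leq1$ on $[0,\infty)$. Hence $\int_0^1|\omega(v-r)|^2dv\ll Ie^{(1-2\nu)r}$, that is,
\[
\int_0^1|\phi_0(e^{v-r})|^2dv\ll Ie^{-2\nu r}.
\]
Since $\phi_0(e^v)$ is $1$-Lipschitz and bounded by $1$, the left side is $\gg|\phi_0(e^{-r})|^3$.
\end{proof}

\begin{proposition}\label{prop:inD}
We have $L_{f_1}\in\mathcal D$.
\end{proposition}

\begin{proof}
Let $a(n)$ now denote the coefficients of $L_{f_1}$. Up to a scalar, each $g\in\mathrm{GL}_2^+(\Q)$ equals $\gamma_1t_n\gamma_2$ with $\gamma_1,\gamma_2\in\SL(\Z)$, where $n=n(g)$ is the determinant of a primitive integral multiple of $g$. The function $\phi_g=y^kf_1\overline{f_1|g}$ is invariant under a subgroup of index $O(n^2)$. It and its gradient are bounded independently of $g$. Let $\kappa(g)$ be its mean.

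Let $\mathbf f$ be the column vector formed by an orthonormal basis of $\mathcal V$. Then $\mathbf f|\gamma=\rho(\gamma)\mathbf f$, with $\rho$ as in Theorem \ref{thm:gap}. The function $\phi_g\circ\gamma_2^{-1}$ is a linear combination of the entries of $y^k\,\mathbf f\otimes\overline{\mathbf f|t_n}$, which transforms by the twist in that theorem. So if $n>n_0$, then $\kappa(g)=0$ and $\phi_g$ has spectral support in $[c,\infty)$. For $n\le n_0$ only the finitely many groups $\Gamma\cap t_n^{-1}\Gamma t_n$ occur. Thus Lemma \ref{lem:horo} applies to a fixed multiple of every $\phi_g-\kappa(g)$, with one value of $\nu$.

We have
\[
\sum_na(un)n^{(k-1)/2}e^{2\pi in\tau}=u^{-1/2}\sum_{b\bmod u}f_1\big|\mat1b0u .
\]
Multiply by $y^k$ and by the conjugate of the same identity for $v$, and average along the line $y=1/(4\pi X)$. The pair $(b,b')$ gives the horocycle mean of $\phi_g$ at height $y/u$, where $g=\mat u{b'-b}0v$ and $n(g)\le uv$. Hence
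\begin{equation}\label{eq:corr}
\sum_na(un)\overline{a(vn)}\,W(n/X)=c(u,v)X+O\big((uv)^2X^{1-2\nu/3}\big).
\end{equation}
Write $d=(u,v)$, $u=du'$ and $v=dv'$. Since $\kappa(g)$ depends only on $b'-b$ modulo $d$, the constant is
\[
c(u,v)=(4\pi)^k\sqrt{u'v'}\sum_{\xi\in d^{-1}\Z/\Z}\kappa\mat{u'}\xi0{v'}.
\]
If $\xi$ has denominator $e$, the last matrix has $n(g)=e^2u'v'$. Therefore $c(u,v)$ is bounded, vanishes for $u'v'>n_0$, and depends on $d$ only through its divisors up to $n_0$. The estimate \eqref{eq:corr} has been proved for $X\geq1$, and it is trivial for $X<1$.

Let $S$ be the set of primes up to $n_0$. For $m=m_S$ and $(uv)_S=1$ we then have $c(mu,mv)=c(m,m)1_{u=v}$. Detecting the condition $n_S=1$ by M\"obius inversion in \eqref{eq:corr}, we obtain the asymptotic formula in (D3). If $b_m\ne0$, it is the coefficient sequence of a non-zero cusp form $f^*$, namely a finite linear combination of forms $f_1|g$. By Lemma \ref{lem:horo}, the constant in (D3) is a positive multiple of the mean of $y^k|f^*|^2$, so it is positive.

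Finally, since $c(p^i,p^i)$ is bounded, \eqref{eq:corr} and a dyadic decomposition give
\[
\limsup_{x\to\infty}\frac1x\sum_{n\le x,\ p^i\mid n}|a(n)|^2\ll p^{-i}.
\]
This proves the second part of (D1).
\end{proof}

\begin{proposition}\label{prop:negl}
The function $L_{f_0}$ is negligible.
\end{proposition}

\begin{proof}
By newform theory, $L_{f_0}$ is a finite linear combination of functions $m^{-s}L_g(s)$, with $g$ a normalized newform. So it suffices to treat $L_g(s)=\sum\lambda_g(n)n^{-s}$. Its local roots have modulus at most $1$, by Deligne and Deligne--Serre, and $V=\sum_{p\le y}|\lambda_g(p)|^2/p$ tends to infinity with $y$, by Rankin--Selberg theory (see \cite[Chapters 5 and 14]{IK}).

Fix $y$ and $w$. Write $L_g=E_yG_y$, where $E_y$ is the product of the Euler factors with $p\le y$. Then $G_y$ satisfies (D2). Lemma \ref{lem:approx} with $D\to\infty$, the mean value theorem and multiplicativity give
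\[
\limsup\E|\Phi_{L,T}(w;G_y)|^2\le\limsup\frac1L\sum_{n\ y\text{-rough}}\frac{|\lambda_g(n)|^2}{n^{1+2\re w/L}}\ll_we^{-V}.
\]
By the Kronecker--Weyl theorem, the mean of $|E_y(\frac12+\frac wL+it)|$ tends to
\[
\prod_{p\le y}\Big(1+\frac{|\lambda_g(p)|^2}{4p}+O(p^{-2})\Big)\ll e^{V/4}.
\]
Cauchy--Schwarz now gives $\limsup\E|\Phi_{L,T}(w;L_g)|^{1/2}\ll_we^{-V/8}$, with a constant independent of $y$. Letting $y\to\infty$, we get convergence to $0$ in probability at each $w$. By (D2) the family is tight, so the convergence holds in $\mathcal H$.
\end{proof}

By Propositions \ref{prop:inD} and \ref{prop:negl}, Theorem \ref{thm:general} applies to $L_f=L_{f_1}+L_{f_0}$, and it gives \eqref{eq:count} and \eqref{eq:sum}. In the other direction, Littlewood's lemma, the concavity of the logarithm and \eqref{eq:meansquare} give
\[
2\pi\sum_{\substack{\beta>1/2\\T<\gamma\le2T}}\Big(\beta-\frac12\Big)=\int_T^{2T}\log|L_f(\tfrac12+it)|\,dt+O(T)\le\frac T2\log\log T+O(T).
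\]
This completes the proof of Theorem \ref{thm:modular}. \qed

\begin{thebibliography}{99}

\bibitem{Ba} B. Bagchi, \emph{The statistical behaviour and universality properties of the Riemann zeta-function and other allied Dirichlet series}, Ph.D. thesis, Indian Statistical Institute, Calcutta, 1981.

\bibitem{BR} R. Balasubramanian and K. Ramachandra, \emph{On the zeros of a class of generalised Dirichlet series XIV}, Proc. Indian Acad. Sci. Math. Sci. \textbf{104} (1994), 167--176.

\bibitem{Be} G. Berger, \emph{Hecke operators on noncongruence subgroups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{319} (1994), 915--919.

\bibitem{BH} E. Bombieri and D. A. Hejhal, \emph{On the distribution of zeros of linear combinations of Euler products}, Duke Math. J. \textbf{80} (1995), 821--862.

\bibitem{BT} A. R. Booker and F. Thorne, \emph{Zeros of $L$-functions outside the critical strip}, Algebra Number Theory \textbf{8} (2014), 2027--2042.

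\bibitem{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{The unbounded denominators conjecture}, arXiv:2109.09040.

\bibitem{CW} A. Carbery and J. Wright, \emph{Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$}, Math. Res. Lett. \textbf{8} (2001), 233--248.

\bibitem{COU} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001), 327--351.

\bibitem{CG} J. B. Conrey and A. Ghosh, \emph{Tur\'an inequalities and zeros of Dirichlet series associated with certain cusp forms}, Trans. Amer. Math. Soc. \textbf{342} (1994), 407--419.

\bibitem{DH} H. Davenport and H. Heilbronn, \emph{On the zeros of certain Dirichlet series I, II}, J. London Math. Soc. \textbf{11} (1936), 181--185, 307--312.

\bibitem{De} P. Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris S\'er. A \textbf{287} (1978), 203--208.

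\bibitem{Ha} A. J. Harper, \emph{Moments of random multiplicative functions, I}, Forum Math. Pi \textbf{8} (2020), e1.

\bibitem{HS} W. Heap and A. Sahay, \emph{The fourth moment of the Hurwitz zeta function}, arXiv:2405.10888.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ., vol. 53, 2004.

\bibitem{JT} B. Jessen and H. Tornehave, \emph{Mean motions and zeros of almost periodic functions}, Acta Math. \textbf{77} (1945), 137--279.

\bibitem{Kan} D. M. Kane, \emph{$k$-independent Gaussians fool polynomial threshold functions}, arXiv:1012.1614.

\bibitem{Kat} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. \textbf{47} (1986), 223--225.

\bibitem{La} R. Lata\l a, \emph{Estimates of moments and tails of Gaussian chaoses}, Ann. Probab. \textbf{34} (2006), 2315--2331.

\bibitem{LP} P. D. Lax and R. S. Phillips, \emph{Scattering theory for automorphic functions}, Ann. of Math. Studies, vol. 87, Princeton Univ. Press, 1976.

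\bibitem{Mo} C. C. Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES \textbf{35} (1968), 5--70.

\bibitem{Pr} G. Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France \textbf{110} (1982), 197--202.

\bibitem{PR} G. Prasad and A. S. Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES \textbf{84} (1996), 91--187.

\bibitem{Sel} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math., vol. 8, Amer. Math. Soc., 1965, 1--15.

\bibitem{Ser} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL$}, Ann. of Math. \textbf{92} (1970), 489--527.

\bibitem{Th} J. G. Thompson, \emph{Hecke operators and noncongruence subgroups} (including a letter from J.-P. Serre), Group theory (Singapore, 1987), de Gruyter, 1989, 215--224.

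\end{thebibliography}

\end{document}
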